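\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Stationary varifolds with singular sets of infinite codimension-one measure,
via an abstract implantation result}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a sequence of nearly flat, two-sheeted stationary varifolds of Euclidean space can be built
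into a single integral varifold which is stationary for a smooth Riemannian metric.
It follows that, for every $m\geq 2$, the singular set of a stationary integral $m$-varifold of codimension one
can have locally infinite $\cH^{m-1}$ measure, and that its branch points can have Minkowski dimension $m$.
The mass near the branch points can in fact decay as slowly as we please.
A related construction gives singular sets of infinite $\cH^{m-1}$ measure for energy minimizing partitions.
The metrics are not real analytic, and we do not decide the Euclidean case.
\end{abstract}

\section{Introduction}

\paragraph{An abstract implantation result}
The quantitative stratification of Cheeger and Naber \cite{CN} turns bounds on the Hausdorff dimension of
a singular set into bounds on its Minkowski dimension.
Focardi, Marchese and Spadaro \cite{FMS} gave an abstract version of it and applied it to Dir-minimizing
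$Q$-valued functions, to varifolds and to almost minimizers of the perimeter.
Naber and Valtorta \cite{NV} later obtained sharp bounds on the measure of the quantitative strata.

These methods reach the whole singular set only when an $\eps$-regularity theorem is available.
When sheets can come together with higher multiplicity, the known Minkowski estimates concern the points
of highest multiplicity: see \cite{FMS,DMSV} for $Q$-valued functions and \cite{Sk,CS} for area minimizing currents.
One would like to know whether the whole singular set has locally finite measure in its natural dimension,
and whether its Minkowski and Hausdorff dimensions agree.

We answer both questions in the negative for stationary integral varifolds in smooth Riemannian manifolds.
The reason is the following principle, which is made precise in Theorem~\ref{t:abstract}.

\begin{quotation}
\noindent\textsc{Implantation:}
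\textit{countably many unrelated two-sheeted minimal pieces, if each is flat enough, all occur in a
compact part of one stationary integral varifold.}
\end{quotation}

The principle has two ingredients:
\begin{itemize}
\item[(a)] two triple junctions can merge into a junction of four sheets and then separate again, so that the
sheet between them disappears and reappears with no unique continuation;
\item[(b)] the errors in the mean curvature of the remaining sheets can be absorbed by the metric, although
these sheets cross each other.
\end{itemize}
Choosing the metric after the surface is a known method. It is used by Simon \cite{Si} and Liu \cite{Liu}
to produce fractal singular sets, and by Halavati and Spolaor \cite{HS} to produce accumulating isolated
singularities. The closest work to ours is that of De Lellis, Hirsch, Lihn and Spolaor \cite{DHLS}, who
construct, for $m\geq3$, stationary hypersurfaces with infinite topology near a flat singular point.

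\paragraph{Application to stationary varifolds}
Let $V$ be a stationary integral $m$-varifold. The set $\Sing V$ consists of the points of its support near which
$V$ is not a constant multiple of a smooth embedded submanifold.
In Euclidean space the bound $\dim_{\cH}\Sing V\leq m-1$, a conjecture recorded in \cite{BDD},
has recently been obtained in \cite{OA1,OA2}. For some classes of varifolds the branch set is known to have Hausdorff
dimension at most $m-2$ \cite{KMW}. For area minimizing currents modulo an odd integer the singular set has locally
finite $\cH^{m-1}$ measure, also in smooth Riemannian manifolds \cite{DHMS}.

We denote by $\Br V\subset\Sing V$ the set of \emph{classical branch points}. Near such a point $V$ is the product of
$\R^{m-2}$ and a branched minimal disc of Euclidean $\R^3$, and the point lies over a true branch point of the disc.
We write $\cT_r(E)$ for the open $r$-neighborhood of a set $E$.

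\begin{thm}\label{t:A}
Let $m\geq2$, let $K\subset(-1,1)$ be nonempty, compact and nowhere dense, and let $\omega:(0,1)\to(0,\infty)$
satisfy $\omega(r)\to0$ as $r\downarrow0$. There are a smooth metric $g$ on $\R^{m+1}$ and an integral $m$-varifold $V$,
stationary for $g$ and with density at most $3$ everywhere, such that
\begin{gather}
\cH^{m-1}(\Sing V\cap U)=\infty,\qquad \cH^{m-2}(\Br V\cap U)=\infty,\label{e:A1}\\
\lim_{r\downarrow0}\frac{\|V\|\big(\cT_r(\Br V\cap U)\big)}{\omega(r)}=\infty\label{e:A2}
\end{gather}
for every bounded open set $U$ which meets $K\times\{(0,0)\}\times\R^{m-2}$.
\end{thm}

With $\omega(r)=1/|\log r|$, both $\Br V\cap U$ and $\Sing V\cap U$ have Minkowski dimension $m$.
Since $\omega$ is arbitrary, almost everywhere regularity admits no universal rate, even if the constants may depend on $V$.
If $K$ has positive length, local finiteness fails at every point of a set of positive $\cH^{m-1}$ measure.
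For $m=2$ the theorem shows that true branch points of a stationary surface can accumulate in the interior, in
contrast with Chang's theorem for area minimizing currents \cite{Ch}.

\paragraph{Application to minimizing partitions}
The singular set can have infinite measure for minimizers too. Consider the energy of immiscible fluids \cite{Wh}.
Given symmetric surface tensions $\sigma_{\alpha\beta}>0$ which satisfy the triangle inequality,
a finite Caccioppoli partition $(E_\alpha)$ of a ball $B\subset(\R^{m+1},g)$ has energy
\[
\cE(E)=\sum_{\alpha<\beta}\sigma_{\alpha\beta}\,\cH^m_g(B\cap\partial^*E_\alpha\cap\partial^*E_\beta).
\]
It is \emph{minimizing} if no partition which agrees with it outside a compact subset of $B$ has less energy.
If the tensions are integers, the interfaces of a minimizer, with multiplicities $\sigma_{\alpha\beta}$,
form a stationary integral varifold $V_E$. A singular point is \emph{flat} if it has a tangent cone supported in a plane.

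\begin{thm}\label{t:B}
Let $m\geq2$ and $\kappa>0$. There are integer tensions for eight fluids, a smooth metric on a ball
$B\subset\R^{m+1}$ centered at $0$, and a minimizing partition $E$ of $B$ with the following properties.
For every neighborhood $U$ of $0$,
\[
\cH^{m-1}(\Sing V_E\cap U)=\infty,
\]
and the flat singular points of $V_E$ in $U$ have lower Minkowski dimension at least $m-\kappa$.
\end{thm}

\paragraph{What remains open}
Both constructions use cutoff functions in an essential way. We prove nothing about the Euclidean metric, or about
real analytic metrics. In particular, we do not settle whether the estimates of \cite{FMS,DMSV} extend to the whole
singular set of a Dir-minimizing function. Also, some of the triangle inequalities in Theorem~\ref{t:B} are equalities.

\paragraph{Plan of the paper}
The implantation result is stated in \S~\ref{s:abstract} and proved in \S~\ref{s:proof}, where we also compare
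our examples with quantitative stratification. The minimal surfaces to be implanted are constructed in
\S~\ref{s:prelim}. Theorem~\ref{t:A} is proved in \S~\ref{s:var} and Theorem~\ref{t:B} in \S~\ref{s:part}.

\section{Abstract implantation}\label{s:abstract}

We work in $\R^3=\C\times\R$, with coordinates $(\zeta,z)$ and $\zeta=x+iy$. Higher dimensions will be reached
by taking products. The Euclidean metric is $g_0$, and $|E|$ is the area of a set $E\subset\C$.
Unless otherwise stated, geometric quantities refer to $g_0$.

\subsection{Lenses}\label{ss:lens}
Let $\eta>0$ be a small absolute constant, fixed in Step~2 of \S~\ref{ss:proof}. We are given the following data.
\begin{itemize}
\item[(a)] Pairwise disjoint open intervals $J_j\subset(-1,1)$, $j\geq1$, and nonempty open intervals $I_j\Subset J_j$.
\item[(b)] A smooth function $w\geq0$ on $\R$ with $\{w>0\}=\bigcup_jI_j$ and $\|w\|_{C^1}\leq\eta$.
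\end{itemize}
A function as in (b) always exists: add bump functions with rapidly decreasing coefficients. Set
\[
L_j=\{x\in I_j,\ |y|<w(x)\},\qquad L=\bigcup_jL_j,\qquad P_\pm=\{\pm y\geq w(x)\}.
\]
The \emph{lenses} $L_j$ have compact closures in the disjoint boxes $O_j=J_j\times(-1,1)$, and
$\C\setminus L=P_+\cup P_-$. Note that $w'=0$ wherever $w=0$.

\subsection{Structural hypotheses}\label{ss:hyp}
For each $j$ we are given open sets $A_j\subset N_j\subset\C$, with $\partial L_j\subset A_j$ and
$\overline{L_j}\subset N_j$, and a family of integral $2$-varifolds $V_j^\eps$ in $N_j\times\R$, defined for
all small $\eps>0$. We assume the following.
\begin{itemize}
\item[(i)] $V^\eps_j$ is stationary for $g_0$, is supported in $\{|z|\leq1\}$, and
$\|V_j^\eps\|(L_j\times\R)\leq3|L_j|$.
\item[(ii)] In $A_j\times\R$ the varifold $V_j^\eps$ is the sum of the graphs of two smooth solutions
$u_j^\eps,v_j^\eps$ of the minimal surface equation. Both tend to $0$ in $C^\infty_{\rm loc}(A_j)$ as $\eps\downarrow0$.
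\end{itemize}
No relation is required between different values of $j$, and no regularity is required away from $A_j\times\R$.

\subsection{The implantation theorem}

\begin{thm}\label{t:abstract}
Under the hypotheses of \S~\ref{ss:hyp} there are numbers $\bar\eps_j>0$ with the following property.
For every choice of $\eps_j\in(0,\bar\eps_j]$ there are a smooth metric $g$ on $\R^3$ and an integral $2$-varifold $V$,
stationary for $g$, such that:
\begin{itemize}
\item[(1)] in $L_j\times\R$ we have $g=g_0$ and $V=V_j^{\eps_j}$, for every $j$;
\item[(2)] the rest of $V$ is the sum of three graphs over $P_+$ and three graphs over $P_-$, each with multiplicity one
and smooth up to the boundary.
\end{itemize}
\end{thm}

\section{Proof of the implantation theorem and comparison with quantitative stratification}\label{s:proof}

For a graph $z=f(\zeta)$ we use the upward unit normal $\nu$ and the mean curvature
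\[
H[f]=\dv\frac{\nabla f}{\sqrt{1+|\nabla f|^2}}.
\]
Along the graph, $\partial_\nu(z-f)=\sqrt{1+|\nabla f|^2}$. We fix a smooth function $\chi:\R\to[0,1]$, supported in
$(-1,1)$ and equal to $1$ near $0$.

The next lemma lets us correct the mean curvature of one surface without disturbing a second surface which crosses it.

\begin{lem}\label{l:metric}
Let $\phi,\psi,\ell$ be smooth functions with $1+\psi|\nabla\ell|^2>0$, and let
\[
g=e^{2\phi}\,(g_0+\psi\,d\ell\otimes d\ell).
\]
Let $\Sigma$ be a smooth surface with Euclidean unit normal $\nu$ and mean curvature vector $H\nu$.
\begin{itemize}
\item[(1)] If $\ell=0$ on $\Sigma$, then $\Sigma$ is $g$-minimal if and only if $H=2\partial_\nu\phi$.
\item[(2)] If $\psi=0$ on $\Sigma$, then $\Sigma$ is $g$-minimal if and only if
$H=2\partial_\nu\phi+\frac12|\nabla^\Sigma\ell|^2\,\partial_\nu\psi$.
\end{itemize}
\end{lem}

\begin{proof}
The $g$-area of a surface is $\int_\Sigma e^{2\phi}\big(1+\psi|\nabla^\Sigma\ell|^2\big)^{1/2}d\cH^2$.
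Move $\Sigma$ with compactly supported normal velocity $\theta\nu$. The derivative of $e^{2\phi}\,d\cH^2$ is
$(2\partial_\nu\phi-H)\,\theta\,e^{2\phi}\,d\cH^2$. In both cases the square root equals $1$ on $\Sigma$.
In case (1) its derivative is zero, because $|\nabla^\Sigma\ell|^2$ vanishes to second order along the variation.
In case (2) its derivative is $\frac12|\nabla^\Sigma\ell|^2\,\theta\,\partial_\nu\psi$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:abstract}}\label{ss:proof}
Of the two sheets which reach the boundary of a lens, the first will be continued over all of $\C\setminus L$.
The second will end in a triple junction. The proof has four steps.

\medskip
\noindent\emph{Step 1: the first sheet.}
Choose $\chi_j\in C^\infty_c(A_j\cap O_j)$ equal to $1$ near $\partial L_j$. Let $u_j=\chi_ju_j^{\eps_j}$ and
$v_j=\chi_jv_j^{\eps_j}$, extended by zero, and let
\[
b_j=\mathbf 1_{\C\setminus L_j}\,\frac{H[u_j]}{2\sqrt{1+|\nabla u_j|^2}}.
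\]
Since $H[u_j]=0$ near $\partial L_j$, we have $b_j\in C^\infty_c(O_j)$. By (ii) we can choose $\bar\eps_j$ so that,
whenever $\eps_j\leq\bar\eps_j$, the $C^j$ norms of $u_j$, $v_j$ and $b_j$ are at most $2^{-j}\eta$.
Then the series $u=\sum u_j$, $v=\sum v_j$ and $b=\sum b_j$ converge in every $C^k$, and
$\|u\|_{C^1},\|v\|_{C^1}\leq\eta$. Outside $\bigcup_jO_j$ these functions vanish with all their derivatives. Hence
\[
b=0\ \text{ on }L,\qquad 2b\sqrt{1+|\nabla u|^2}=H[u]\ \text{ on }\C\setminus L.
\]
Define
\[
\ell=z-u(\zeta),\qquad\phi=b(\zeta)\,\ell .
\]
By Lemma~\ref{l:metric}\,(1), the graph of $u$ over $P_\pm$ is minimal for every metric of the form
$e^{2\phi}(g_0+\psi\,d\ell\otimes d\ell)$. We are still free to choose $\psi$.

\medskip
\noindent\emph{Step 2: four wings.}
For a smooth function $h$ on $\C$, let $\Gamma_\pm(h)$ be the graph of $h$ over the curve $\partial P_\pm$.
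Let $n_\pm(h)$ be the unit vector along $\Gamma_\pm(h)$ which is tangent to the graph of $h$, is normal to
$\Gamma_\pm(h)$, and points towards $P_\pm$.

We attach two surfaces to $\Gamma_+(v)$. They leave it in the directions
\begin{equation}\label{e:dir}
\tfrac12\,n_+(v)+\tfrac{\sqrt3}2\,\nu\qquad\text{and}\qquad\tfrac12\,n_+(v)-\tfrac{\sqrt3}2\,\nu ,
\end{equation}
where $\nu$ is the normal of the graph of $v$. They will be the graphs of two functions $f_1,f_2$ on $P_+$,
where we use the coordinates $x$ and $s=y-w(x)\geq0$. The conditions just stated prescribe $f_k$ and $\partial_sf_k$ on
$\{s=0\}$ as smooth functions of $x$. We fix $\eta<1/10$ so small that the prescribed values of $\partial_sf_1$ and
$\partial_sf_2$ are within $1/10$ of $\sqrt3$ and $-\sqrt3$ respectively.

Consider the error
\[
E[f]=H[f]-2\,\partial_\nu\phi ,
\]
with the last term evaluated on the graph of $f$. This is a quasilinear elliptic operator with smooth coefficients,
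so the equation $E[f]=0$ can be solved for $\partial_s^2f$. Differentiating it repeatedly in $s$ determines, from the
Cauchy data, all the derivatives $\partial^i_sf(x,0)$ of a formal solution as smooth functions of $x$.
By Borel's lemma there are smooth functions $f_1,f_2$ on $P_+$ with these Taylor series. Thus
\begin{equation}\label{e:flat}
E[f_k]\ \text{ vanishes to infinite order on }\{s=0\}.
\end{equation}
For $|x|\geq2$ we can take $f_k=\pm\sqrt3\,s$. Write $f_k=f_k(x,0)+s\,\partial_sf_k(x,0)+R_k$, with $R_k=O(s^2)$,
and replace $R_k$ by $\chi(s/s_0)R_k$ for a small $s_0>0$. This preserves \eqref{e:flat} and gives
\begin{equation}\label{e:sep}
\partial_sf_1\geq\tfrac32,\qquad\partial_sf_2\leq-\tfrac32,\qquad f_1-f_2\geq3s\qquad\text{on }P_+ .
\end{equation}
In the same way, using $n_-(v)$ and $s=-y-w(x)$, we construct $f_3$ and $f_4$ on $P_-$.
We call the four graphs $W_1,\dots,W_4$ the \emph{wings}.

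\medskip
\noindent\emph{Step 3: the metric.}
By \eqref{e:sep} and $|\nabla u|\leq\eta$, the function $\ell$ has no critical point on any wing.
Hence
\[
c_k=\frac{4\,E[f_k]}{|\nabla^{W_k}\ell|^2\sqrt{1+|\nabla f_k|^2}}
\]
is a smooth function on the domain of $f_k$, and it vanishes to infinite order on $\{s=0\}$. Set
\[
\Psi_k=c_k(\zeta)\,\big(z-f_k(\zeta)\big)\,\chi\Big(\frac{z-f_k(\zeta)}{s}\Big)
\]
over the interior of that domain, and $\Psi_k=0$ elsewhere. Differentiating the cutoff produces only negative powers of $s$.
So every derivative of $\Psi_k$ tends to $0$ locally uniformly as $s\downarrow0$, and $\Psi_k$ is smooth on $\R^3$. Define
\[
\psi=\tfrac12\sin(\Psi_1+\dots+\Psi_4),\qquad g=e^{2\phi}(g_0+\psi\,d\ell\otimes d\ell).
\]
Since $|\nabla\ell|^2<2$, this is a smooth metric. It equals $g_0$ on $L\times\R$, and it equals $e^{2\phi}g_0$
at every point over $\partial P_\pm$.

By \eqref{e:sep}, near an interior point of $W_k$ all the $\Psi_i$ with $i\neq k$ vanish. Therefore on $W_k$
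\[
\psi=0,\qquad
\tfrac12|\nabla^{W_k}\ell|^2\,\partial_\nu\psi=\tfrac14|\nabla^{W_k}\ell|^2\,c_k\sqrt{1+|\nabla f_k|^2}=E[f_k].
\]
By Lemma~\ref{l:metric}\,(2) the four wings are $g$-minimal.

\medskip
\noindent\emph{Step 4: stationarity.}
Let $V$ be the sum of the restrictions of the $V_j^{\eps_j}$ to $L_j\times\R$, of the graphs of $u$ over $P_+$ and
$P_-$, and of the four wings. By (i) it has locally finite mass, so it is an integral varifold. It satisfies (1) and (2).

Let $Y$ be a smooth compactly supported vector field. For $h\in\{u,v\}$ put
\[
\cB_h=\sum_\pm\int_{\Gamma_\pm(h)}e^{2\phi}\,Y\cdot n_\pm(h)\,d\cH^1 .
\]
The first variation of a $g$-minimal surface is the integral of $Y$ against its outer conormal.
On all our boundary curves $g=e^{2\phi}g_0$, so the conormals have their Euclidean directions.
The two graphs of $u$ therefore contribute $-\cB_u$ to the first variation of $V$. The two vectors in \eqref{e:dir} add up to $n_+(v)$,
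and likewise on the other side, so the wings contribute $-\cB_v$.

Next consider $V_j^{\eps_j}$ restricted to $L_j\times\R$, where the metric is Euclidean. Write $Y=\chi_jY+(1-\chi_j)Y$.
The restriction of the second field to $L_j\times\R$ has compact support there, so by (i) it contributes nothing.
To the first field we apply (ii) and the divergence theorem. Since $u=u_j^{\eps_j}$, $v=v_j^{\eps_j}$ and $b=0$ near
$\partial L_j$, the result is the part of $\cB_u+\cB_v$ which lies over $x\in I_j$.

Summing over $j$, we are left with the part of $-\cB_u-\cB_v$ which lies over $\{w=0\}$. There $w'=0$ as well.
So the curves $\Gamma_+(h)$ and $\Gamma_-(h)$, parametrized by $x$, have the same position and velocity, and
$n_-(h)=-n_+(h)$. The two integrands cancel, and $V$ is stationary. \qed

\subsection{Comparison with quantitative stratification}
The estimates of \cite{CN,FMS,NV} concern the points at which a varifold stays at distance at least $\delta$
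from every sufficiently symmetric cone, at all scales. Their constants depend on $\delta$.
In Theorem~\ref{t:abstract} the $j$-th piece can be as close as we wish to a double plane, while its singular set
is as large as we wish. Its singular points are then detected only for very small $\delta$, or not at all.
This is why Theorem~\ref{t:A} does not contradict those estimates. It also explains the role of the assumption in
\cite[Theorem~2.4]{FMS} that the strata do not depend on $\delta$.

\section{Preliminary results on branched minimal surfaces}\label{s:prelim}

\subsection{The Weierstrass representation}
We use the classical representation in the following form.

\begin{lem}\label{l:W}
Let $\zeta,F,G$ be holomorphic functions on a Riemann surface, with $d\zeta\,dG=(dF)^2$. Then
$X=(\zeta-\overline G,\,2\Re F)$ is harmonic and weakly conformal.
\end{lem}

\begin{proof}
Harmonicity is clear. Let $Z=\zeta-\overline G$, and let $\partial$ be the complex derivative in a local coordinate.
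The sum of the squares of the three components of $\partial X$ is
$\partial Z\,\partial\overline Z+(\partial F)^2=-\partial\zeta\,\partial G+(\partial F)^2=0$.
\end{proof}

\subsection{Nearly flat surfaces with many branch points}\label{ss:patch}
Let $R\subset\C$ be a closed square, divided into an even number of equal squares of side $\rho$. Let $\Lambda$ be the
set of their centers, and let $D\supset R$ be an open disc. Set
\[
p(\zeta)=\prod_{\lambda\in\Lambda}(\zeta-\lambda),\qquad M=\{(\zeta,\xi)\in\C^2:\ \xi^2=p(\zeta)\}.
\]
The zeros of $p$ are simple, so $M$ is a Riemann surface. Let $G$ be a polynomial with $G'=\frac94\,p\,(p')^2$, and define
\[
Z_\eps(\zeta)=\zeta-\eps^2\,\overline{G(\zeta)},\qquad X_\eps(\zeta,\xi)=\big(Z_\eps(\zeta),\,2\eps\Re\xi^3\big).
\]
Fix a disc $D'\Supset D$. For small $\eps$ the map $Z_\eps$ is a diffeomorphism of $D'$ onto a neighborhood of
$\overline D$, and it tends smoothly to the identity as $\eps\downarrow0$.
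Let $V^\eps$ be the varifold in $D\times\R$ parametrized by $X_\eps$ on $\{\zeta\in D'\}$, and let
$\Sigma^\eps=X_\eps(\{\zeta\in R\})$.

\begin{lem}\label{l:patch}
For all sufficiently small $\eps>0$ the following hold.
\begin{itemize}
\item[(1)] $V^\eps$ is stationary. It is a two-valued graph over $D$ whose height and slope tend uniformly to $0$ with $\eps$.
\item[(2)] Over a fixed open set $A\Subset D\setminus R$ it is the sum of two smooth minimal graphs, which tend smoothly to $0$.
\item[(3)] The points $X_\eps(\lambda,0)$, $\lambda\in\Lambda$, belong to $\Br V^\eps$. Every point of $\Sigma^\eps$ lies
within distance $2\rho$ of one of them, and $\|V^\eps\|(\Sigma^\eps)\geq|R|$.
\item[(4)] $\cH^1(\Sing V^\eps\cap\Sigma^\eps)\geq|R|/(4\rho)$.
\end{itemize}
\end{lem}

\begin{proof}
On $M$ we have $d(\xi^3)=\frac32\,\xi\,p'\,d\zeta$. So Lemma~\ref{l:W} applies to $\zeta$, $\eps\xi^3$ and $\eps^2G$.
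The map $X_\eps$ is therefore harmonic and weakly conformal. It is proper over $D\times\R$, and so $V^\eps$ is stationary.
This varifold is the graph of $\pm2\eps\,(\Re p^{3/2})\circ Z_\eps^{-1}$, and the derivative of $p^{3/2}$ is bounded on $D'$.
This gives (1). Since $p$ has even degree and all its zeros lie in $R$, it has a holomorphic square root on
$\C\setminus R$. This gives (2).

Near $(\lambda,0)$ the function $\xi$ is a coordinate on $M$, and $\zeta-\lambda$ vanishes to order two.
So $X_\eps$ has a branch point there. It is a true branch point, because the last component of $X_\eps$ is odd in $\xi$ and
not identically zero. The rest of (3) follows because, as $\eps\downarrow0$, $X_\eps$ tends uniformly to $(\zeta,0)$ and the
mass of $\Sigma^\eps$ tends to $2|R|$.

Finally, suppose that $p(\zeta)$ is real and negative. Then $\xi^3$ is purely imaginary, and the two sheets meet at
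$(Z_\eps(\zeta),0)$. This point has density $2$ and is a limit of points of density $1$, so it is singular.
For $\lambda\in\Lambda$ and $0<r<\rho/2$, the polynomial $p$ has winding number $1$ on the circle $|\zeta-\lambda|=r$.
It therefore takes a negative value on each of these circles. Since $\zeta\mapsto|\zeta-\lambda|$ is $1$-Lipschitz,
the set $\{p<0\}$ has length at least $\rho/2$ in the disc $|\zeta-\lambda|<\rho/2$.
There are $|R|/\rho^2$ such discs, and they are disjoint and contained in $R$.
For small $\eps$ the map $Z_\eps^{-1}$ is $2$-Lipschitz, and (4) follows.
\end{proof}

\section{Stationary varifolds with large singular sets}\label{s:var}

\begin{proof}[Proof of Theorem~\ref{t:A}]
We treat $m=2$ first. On bounded sets every smooth metric is comparable with $g_0$. We may therefore estimate
measures with $g_0$, and we allow for a fixed factor in distances.

\medskip
\noindent\emph{Step 1: choice of the data.}
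Let $(U_k)$ be a list of the open intervals with rational endpoints which meet $K$, each repeated infinitely often.
Choose inductively open intervals $J_j\subset U_j\cap(-1,1)$ whose closures are disjoint from $K$ and from each other.
This is possible because $U_j\setminus\bigcup_{i<j}\overline{J_i}$ is a neighborhood of a point of $K$, and $K$ is nowhere
dense. Each $U_k$ then contains infinitely many $J_j$.

Choose $I_j$ and $w$ as in \S~\ref{ss:lens}, and closed squares $R_j\subset L_j$. The numbers
\[
a_j=\min_{k\leq j}\ \sum_{i>j,\ J_i\subset U_k}|R_i|
\]
are positive. Choose $r_j$ decreasing strictly to $0$ so that
\begin{equation}\label{e:rj}
\omega(r)\leq a_j/j\qquad\text{for }0<r\leq r_j .
\end{equation}
Divide $R_j$ into an even number of equal squares of side $\rho_j\leq\min\{|R_j|,\,r_j/j\}$.

Let $V_j^\eps$ be the family of \S~\ref{ss:patch} for this division, over a disc $N_j\supset\overline{L_j}$.
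Let $A_j\Subset N_j\setminus R_j$ be an open neighborhood of $\partial L_j$. By Lemma~\ref{l:patch}\,(1) and (2) the
hypotheses of \S~\ref{ss:hyp} hold. Choose $\eps_j\leq\bar\eps_j$ so small that the conclusions of Lemma~\ref{l:patch} hold, that the slope
of $V_j^{\eps_j}$ is at most $1$, and that the corresponding set $\Sigma_j=\Sigma^{\eps_j}$ lies in $L_j\times(-1/j,1/j)$.
Let $g$ and $V$ be given by Theorem~\ref{t:abstract}.

\medskip
\noindent\emph{Step 2: the density.}
Over $L$ the density of $V$ is at most $2$, and over the interior of $P_\pm$ it is at most $3$.
Over a point of $\partial P_\pm$ with $w>0$ at most five half-sheets meet, so the density is at most $5/2$.
Now let $\zeta_0$ be a real point with $w(\zeta_0)=0$. The six graphs over $P_\pm$ contribute at most $1/2$ each.
The part of $V$ over $L$ contributes nothing: it is a two-valued graph with slope at most $1$, and
$|L\cap\{|\zeta-\zeta_0|<r\}|=O(r^3)$. So the density is at most $3$ everywhere.

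\medskip
\noindent\emph{Step 3: the singular set.}
Let $U$ be a bounded open set containing $(x_0,0,0)$, with $x_0\in K$. Since $w(x_0)=0$, there is $k$ such that
$\Sigma_i\subset U$ for all large $i$ with $J_i\subset U_k$. There are infinitely many such $i$.
By Lemma~\ref{l:patch}\,(3) and (4), each of the disjoint sets $\Sigma_i$ contains classical branch points and a subset of
$\Sing V$ of length at least $|R_i|/(4\rho_i)\geq1/4$. This proves \eqref{e:A1}.

Now let $r$ be small, and let $j\geq k$ be the index with $r_{j+1}<r\leq r_j$. For $i>j$ we have $2\rho_i<2r/j$.
By Lemma~\ref{l:patch}\,(3), if $j$ is large then $\cT_r(\Br V\cap U)$ contains $\Sigma_i$ for every $i>j$ with
$J_i\subset U_k$. This is true whether distances are measured with $g$ or with $g_0$. By \eqref{e:rj},
\[
\|V\|\big(\cT_r(\Br V\cap U)\big)\geq\sum_{i>j,\ J_i\subset U_k}|R_i|\geq a_j\geq j\,\omega(r).
\]
Since $j\to\infty$ as $r\downarrow0$, this proves \eqref{e:A2}.

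\medskip
\noindent\emph{Step 4: higher dimensions.}
For $m>2$ take $V\times\R^{m-2}$, with the product of $g$ and the Euclidean metric. It is stationary and has the same densities.
Its singular set is $\Sing V\times\R^{m-2}$, and its classical branch points include $\Br V\times\R^{m-2}$.
Every admissible $U$ contains the product of a set as in Step~3 and a ball of $\R^{m-2}$, so \eqref{e:A1} and
\eqref{e:A2} follow from the case $m=2$.
\end{proof}

\section{Application to minimizing partitions}\label{s:part}

We do not know whether the varifolds of \S~\ref{s:var} minimize any energy. To prove Theorem~\ref{t:B} we replace the
chain of lenses by one narrow face of a calibrated cone. As before, we begin in $\R^3$.

\subsection{A calibrated cone with a narrow face}
Let $\tau>0$ be small and such that $\sqrt{2+\tau^2}$ is rational. Set $\theta_0=\arctan\tau$ and
$\gamma=\pi/(24\theta_0)$. We take $\tau$ so small that
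\begin{equation}\label{e:gamma}
\gamma>1\qquad\text{and}\qquad\frac{2\gamma}{\gamma+1}>2-\kappa .
\end{equation}
In the coordinates $(x,y,z)$ consider the points
\[
p_1=(0,0,1),\quad p_2=(0,0,-1),\quad p_3=(-\tau,1,0),\quad p_4=(-\tau,-1,0).
\]
Their mutual distances are $2$ and $\sqrt{2+\tau^2}$. Choose a positive integer $N$ such that all the numbers $N|p_i-p_j|$ are integers.
The open cones
\[
C_i=\{X\in\R^3:\ X\cdot p_i>X\cdot p_j\ \text{ for all }j\neq i\}
\]
partition $\R^3$ up to their common boundary $S=\bigcup_i\partial C_i$. The face between $C_1$ and $C_2$ is the sector
\[
S_{12}=\{z=0,\ |\arg\zeta|<\theta_0\}.
\]
The points of $\{z=0\}$ with $\theta_0<|\arg\zeta|<\pi$ lie in $C_3\cup C_4$.

The next lemma is the paired calibration argument of Lawlor and Morgan \cite{LM}. We regard the $p_i$ as vectors of
$\R^{m+1}=\R^3\times\R^{m-2}$.

\begin{lem}\label{l:cal}
Let $g$ be a metric on a ball $B\subset\R^{m+1}$ with $g\geq g_0$, and with $g=g_0$ on $S\times\R^{m-2}$.
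Then the partition $(C_i\times\R^{m-2})_i$ is minimizing in $(B,g)$ for the tensions $|p_i-p_j|$.
\end{lem}

\begin{proof}
For a Caccioppoli partition $(D_i)$ put $P=\sum_ip_i\mathbf 1_{D_i}$. If $\nu_{ij}$ is the unit normal pointing from $D_i$
to $D_j$, then
\[
(\dv P)(B)=\sum_{i<j}\int_{B\cap\partial^*D_i\cap\partial^*D_j}(p_j-p_i)\cdot\nu_{ij}\,d\cH^m .
\]
The left-hand side does not change when the partition is modified in a compact subset of $B$.
The right-hand side is at most the Euclidean energy, and hence at most the energy for $g$.
For the given partition both inequalities are equalities, since $\nu_{ij}=(p_j-p_i)/|p_j-p_i|$ and $g=g_0$ on its interfaces.
\end{proof}

\subsection{A minimal sheet which oscillates about the face}
Let $\mathfrak s$ be the Weierstrass sigma function of the lattice $\Z+i\Z$. It is entire, it has a simple zero at each lattice point,
and $|\mathfrak s(q)|\leq Ce^{\pi|q|^2/2}$. On the sector $|\arg\zeta|<4\theta_0$ define
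\[
q=\zeta^{-\gamma},\qquad F(\zeta)=\mathfrak s(q)^2\,e^{-10q^2},\qquad G(\zeta)=\int_0^\zeta F'(\zeta')^2\,d\zeta' .
\]
On this sector $|\arg q|<\pi/6$, so $\Re q^2\geq|q|^2/2$ and $|F|\leq C\exp(-|\zeta|^{-2\gamma})$.
By the Cauchy estimates there is $c>0$ such that $F$, $G$ and each of their derivatives are
$O\big(\exp(-c|\zeta|^{-2\gamma})\big)$ as $\zeta\to0$ in $|\arg\zeta|\leq3\theta_0$.

Let $a=a(\arg\zeta)$ be a smooth function equal to $1$ for $|\arg\zeta|\leq2\theta_0$ and to $0$ for
$|\arg\zeta|\geq3\theta_0$. Set
\[
X(\zeta)=\big(\zeta-a\,\overline G,\ 2a\Re F\big).
\]
This map is smooth near $0\in\C$ and agrees with $(\zeta,0)$ to infinite order at $0$. Near the origin its image $\Sigma$ is
thus a smooth graph. Let $\nu(\zeta)$ and $H(\zeta)$ be its normal and its mean curvature.
By Lemma~\ref{l:W}, $H=0$ unless $2\theta_0\leq|\arg\zeta|\leq3\theta_0$. Since $\gamma>1$, we also have
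$|H|\leq e^{-1/|\zeta|}$ near $0$.

\begin{lem}\label{l:conf}
There is a smooth function $\phi\geq0$ near $0\in\R^3$ which vanishes on $S$ and is such that $\Sigma$ is minimal for $e^{2\phi}g_0$.
\end{lem}

\begin{proof}
The map $(\zeta,t)\mapsto X(\zeta)+t\nu(\zeta)$ gives coordinates near $0$, and its differential at $0$ is the identity.
Let $\tilde a=\tilde a(\arg\zeta)\geq0$ be smooth, equal to $1$ for $2\theta_0\leq|\arg\zeta|\leq3\theta_0$, and supported in
$\frac32\theta_0\leq|\arg\zeta|\leq4\theta_0$. Choose $\delta>0$ so small that the closed cone
\[
\big\{\tfrac32\theta_0\leq|\arg\zeta|\leq4\theta_0,\ \ |z|\leq\delta|\zeta|\big\}
\]
meets $S$ only at the origin. In the coordinates $(\zeta,t)$ define
\[
\phi=\chi\Big(\frac t{\delta|\zeta|}\Big)\Big(\tilde a\,e^{-1/|\zeta|}+\tfrac12\,H(\zeta)\,t\Big),
\]
with $\phi=0$ for $\zeta=0$. The second factor vanishes to infinite order at $\zeta=0$, so $\phi$ is smooth.
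It is nonnegative near the origin, because $|H|\leq\tilde a\,e^{-1/|\zeta|}$. Since the change of coordinates is tangent to the
identity, near the origin the support of $\phi$ meets $S$ only at $0$. Finally $2\partial_\nu\phi=H$ on $\Sigma$, and we
conclude by Lemma~\ref{l:metric} with $\psi\equiv0$.
\end{proof}

\subsection{The partition and its singular set}

\begin{proof}[Proof of Theorem~\ref{t:B}]
Let $g$ be the product of $e^{2\phi}g_0$ and the Euclidean metric of $\R^{m-2}$. Let $\Omega_0$ and $\Omega_1$ be the two
sides of the smooth $g$-minimal hypersurface $\Sigma\times\R^{m-2}$.
We use the standard fact that $\Omega_0$ then minimizes the $g$-perimeter in a sufficiently small ball $B$ centered at $0$.
(A small disc in the hypersurface is strictly stable. By the implicit function theorem it is a leaf of a foliation by minimal
hypersurfaces, and the unit normal of the foliation is a calibration.)

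Label eight fluids by the pairs $(i,k)\in\{1,2,3,4\}\times\{0,1\}$, and set
\[
\sigma_{(i,k)(j,l)}=N|p_i-p_j|+|k-l|,\qquad E_{(i,k)}=(C_i\times\R^{m-2})\cap\Omega_k\cap B .
\]
The tensions are positive integers and satisfy the triangle inequality. Any partition with these labels induces a partition
into four sets, by forgetting $k$, and a partition into two sets, by forgetting $i$. Its energy is $N$ times the energy of the
first, as in Lemma~\ref{l:cal}, plus the area of the interface of the second. The partition $E$ minimizes both terms, so it is minimizing.

The varifold $V_E$ is the product with $\R^{m-2}$ of the weighted cone $S$ plus the surface $\Sigma$.
So it suffices to estimate its singular set when $m=2$. Let $\zeta\neq0$ be small, with $|\arg\zeta|\leq\frac34\theta_0$ and
$\Re F(\zeta)=0$. Then $X(\zeta)\in\Sigma\cap S_{12}$. The density at this point is $2N+1$, while arbitrarily close points of
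$\Sigma$ have density $1$. So $X(\zeta)$ is singular. If moreover $F(\zeta)=0$, then $F'(\zeta)=0$, the two surfaces are
tangent, and the singular point is flat.

In the rest of the proof $c>0$ denotes constants which depend only on $\gamma$. For large $T$ there are at least $cT^2$ lattice
points $q$ with $T\leq|q|\leq2T$ and $|\arg q|\leq\pi/48$. The corresponding points $\zeta=q^{-1/\gamma}$ are zeros of $F$.
They satisfy $|\arg\zeta|\leq\theta_0/2$ and $|\zeta|\leq T^{-1/\gamma}$, and their mutual distances are at least
\[
\rho=c\,T^{-1-1/\gamma}.
\]
The map $X$ is bi-Lipschitz near $0$. Hence, for all large $T$, the set $U$ contains at least $cT^2$ flat singular points
at mutual distances at least $\rho/2$. Their lower Minkowski dimension is therefore at least $2\gamma/(\gamma+1)$,
which exceeds $2-\kappa$ by \eqref{e:gamma}.

For large $T$ the discs of radius $\rho/2$ about these zeros are disjoint and lie in $|\arg\zeta|\leq\frac34\theta_0$,
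and their images under $X$ lie in $U$.
The harmonic function $\Re F$ vanishes at the center of each disc. By the mean value property it also vanishes somewhere on every
concentric circle. So its zero set has length at least $\rho/2$ in each disc, and
\[
\cH^1(\Sing V_E\cap U)\geq c\,T^2\rho\geq c\,T^{1-1/\gamma}.
\]
Since $\gamma>1$, letting $T\to\infty$ completes the proof.
\end{proof}

\end{document}
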